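\documentclass[10pt,a4paper]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\ad}{\mathop{\rm ad}\nolimits}
\newcommand{\tr}{\mathop{\rm tr}\nolimits}
\newcommand{\pr}{\mathop{\rm pr}\nolimits}
\newcommand{\End}{\mathop{\rm End}\nolimits}
\newcommand{\id}{{\rm id}}
\newcommand{\Pcl}{P_{\rm cl}}
\newcommand{\Psl}{P_{\rm sl}}
\newcommand{\Posp}{P_{\rm osp}}
\newcommand{\Pexc}{P_{\rm exc}}
\newcommand{\br}[1]{\langle#1\rangle}
\newcommand{\pf}[1]{\par\medskip\noindent{\bf Proof#1\ }}
\newcommand{\qed}{\hspace*{\fill}$\square$\par\medskip}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{conjecture}[lemma]{Conjecture}
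\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{rem}[lemma]{Remark}
\newenvironment{definition}{\begin{defn}\rm}{\end{defn}}
\newenvironment{remark}{\begin{rem}\rm}{\end{rem}}

\begin{document}

\title{Relations in the algebra $\Lambda$ and the exceptional series}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Let $\Lambda_0$ be the subalgebra of Vogel's algebra $\Lambda$ generated by $t$ and
the $x_n$. We prove a relation in $\Lambda_0$ that holds at only finitely many
points of the exceptional line. It follows that Deligne's conjecture on the
exceptional series of Lie algebras is false. It also follows that all characters
of $\Lambda_0$ belong to the known families, with at most thirteen explicit
exceptions up to scaling. Finally, we show that the dimension of $\Lambda_0$ in
degree $d$ is $\frac53d+O(1)$.
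\end{abstract}

\section{Main Results}

Finite type invariants of knots and $3$-manifolds are described by graphs with
univalent vertices (legs) and cyclically oriented trivalent vertices, modulo the
antisymmetry relation (AS) and the Jacobi relation (IHX); see \cite{BN}.
All rings and fields in this paper contain $\Q$.

\begin{definition}
We write $F(n)$ for the $\Q$-span, modulo (AS) and (IHX), of the connected graphs
with $n$ numbered legs and at least one trivalent vertex. Vogel's algebra $\Lambda$ is
the antisymmetric part of $F(3)$, with insertion at a trivalent vertex as its product.
\end{definition}

\noindent
This algebra is commutative and graded, and it acts on every $F(n)$. The triangle is
an element $t$ of degree $1$. A wheel with $n+1$ spokes, $n$ of which end in order on
a line, is an element $x_n$ of degree $n$. Here $x_1=2t$ and $x_2=t^2$, and we put $x_0=0$.
These elements generate a subalgebra $\Lambda_0$. No element of $\Lambda$ outside
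$\Lambda_0$ is known.

Let $R=\Q[t,\sigma,\omega]$ be the ring of symmetric polynomials in $\alpha,\beta,\gamma$, where
$$t=\alpha+\beta+\gamma,\qquad \sigma=\alpha\beta+\beta\gamma+\gamma\alpha+2t^2,\qquad
\omega=(t+\alpha)(t+\beta)(t+\gamma).$$
Put $R_0=\Q[t]\oplus\omega R$, $\omega_1=\sigma\omega$ and $p=\alpha\beta\gamma=\omega-t\sigma$.
Define
\begin{equation}\label{rec}
y_0=-1,\quad y_1=3t,\quad y_2=t^2,\quad
y_{n+3}=t\,y_{n+2}-(\sigma-2t^2)\,y_{n+1}+p\,y_n-2p\,(2t)^n .
\end{equation}
In the following products, the factor shown runs through its distinct images under
permutations of $\alpha,\beta,\gamma$:
$$\Psl=\prod(\alpha+\beta),\qquad \Posp=\prod(\alpha+2\beta),\qquad
\Pexc=\prod(3\alpha-2t),\qquad \Pcl=t\,\omega\,\Psl\Posp .$$
We shall use three known facts; \cite{KS} is a recent survey.
\begin{enumerate}
\item[(F1)] The elements $t$ and $y_n$ generate $R_0$, and there is a surjection of graded
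algebras $\varphi:R_0\to\Lambda_0$ with $\varphi(t)=t$ and $\varphi(y_n)=2x_n-t^n$.
This is what Kneissler's $P$- and $Q$-relations amount to; see \cite{Kn2} and \cite{Vo}.
\item[(F2)] $F(1)=0$, while $F(0)$ and $F(2)$ are free $\Lambda$-modules on the
theta graph and on the bubble \cite{Vo}.
\item[(F3)] $\varphi(\Pcl\Pexc)=0$ \cite[Theorem 8.4]{Vo}. This relation of degree $16$ shows that
$t$ is a zero divisor, contrary to a conjecture in \cite{Kn2}.
\end{enumerate}

\noindent
The zeros of $\Pcl$ give the characters of $\Lambda_0$ that belong to the families
$sl$, $osp$ and $D(2,1;\cdot)$. The zeros of $\Pexc$ form the {\sl exceptional line}
$\gamma=2\alpha+2\beta$, which contains the five exceptional Lie algebras. Every relation known
so far holds along this entire line, and the line has been expected to be a family too.

To make this precise, let $\g$ be a metric Lie algebra (one with a nondegenerate invariant
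symmetric form) in a symmetric tensor category. Let $\xi_i\otimes\xi_i$ be the inverse of
the form, with summation understood. Put $\psi=-\ad\xi_i\otimes\ad\xi_i$ and
$\tau(a\otimes b)=(a,b)\,\xi_i\otimes\xi_i$. The {\sl exceptional relation} is
\begin{equation}\label{exc}
(\ad\xi_i)^2=6(\alpha+\beta)\ \mbox{ on }\g,\qquad
(\psi-\alpha)(\psi-\beta)=-\tfrac12\alpha\beta\,\tau\ \mbox{ on }S^2\g .
\end{equation}
Deligne's conjecture \cite{De1} contains the following statement.

\begin{conjecture}\label{conj}
For an indeterminate ratio $\alpha:\beta$, some nonzero metric Lie algebra in some
symmetric tensor category satisfies {\rm(\ref{exc})}.
\end{conjecture}

\begin{remark}
The evidence for this consists of uniform decompositions of tensor powers, in
\cite{De1}, \cite{CM} and, through the fifth power, \cite{We2}; see also \cite{Cv} and
\cite{MST}. Negative results for other rows of the magic square are due to Thurston \cite{Th} and
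Westbury \cite{We1}.
\end{remark}

\noindent
Our main result involves the quadratic polynomials $\ell_{i,j}=(i+j)^2(9\sigma-20t^2)-ij\,t^2$.
On the exceptional line, $\ell_{i,j}$ equals $-9(j\alpha-i\beta)(i\alpha-j\beta)$, so it singles out
the point $(i,j,2i+2j)$. Let
$$L_-=\ell_{6,-1}\,\ell_{4,-1}\,\ell_{3,-1}\,\ell_{5,-2}\,\ell_{5,-3},\qquad
L_+=\prod_{0\le j\le i\le 6,\ \gcd(i,j)=1}\ell_{i,j}.$$
The five factors of $L_-$ belong to $E_8,E_7,E_6,F_4,G_2$. The product $L_+$ has thirteen factors.

\begin{theorem}\label{main}
There is an $m\ge1$ such that $\varphi(\Pcl L_-L_+)^m=0$ is an identity in $\Lambda$.
\end{theorem}

\noindent
This relation is not divisible by $\Pexc$, so it does not follow from those of Kneissler and Vogel.

\begin{corollary}\label{corchar}
Let $\chi$ be a homomorphism from $\Lambda_0$ to an algebraically closed field. Then
$\chi\varphi$ is the evaluation at a zero of $\Pcl$, or at a multiple of a point
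$(i,j,2i+2j)$ for which $\ell_{i,j}$ is one of the eighteen factors of $L_-L_+$.
\end{corollary}

\begin{corollary}\label{cordel}
Conjecture \ref{conj} is false. More precisely, let $\g\ne0$ satisfy {\rm(\ref{exc})} over a field,
with $\alpha+\beta\ne0$. Then the unordered ratio $\alpha:\beta$ is one of
$$6:-1,\quad 4:-1,\quad 3:-1,\quad 5:-2,\quad 2:-1,\quad 5:-3,\quad 3:-2,\quad 4:-3,\quad 5:-4,$$
which belong to $E_8,E_7,E_6,F_4,D_4,G_2,A_2,A_1,osp(1|2)$, or one of the thirteen ratios
$i:j$ with $0\le j\le i\le6$.
\end{corollary}

\noindent
Let $\lambda_d$ be the dimension of $\Lambda_0$ in degree $d$. Kneissler proved
$\lambda_d\le d^2/12+O(1)$, and (F3) improves this to $8d/3+O(1)$. In the other direction,
Vogel showed that $\lambda_d\ge\lfloor5d/3\rfloor-2$ for $d\ge21$; see \cite[Remark 1.8]{Kn2}.
We prove that the lower bound is sharp up to an additive constant.

\begin{theorem}\label{growth}
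$\lambda_d=\frac53\,d+O(1)$.
\end{theorem}

\begin{remark}
The known characters give $\ker\varphi\subset\Pcl\,(\Pexc R+L_-R)$. Equality would be a
complete presentation of $\Lambda_0$, and we do not prove it. Theorem \ref{growth} says that the
codimension is bounded independently of the degree. We do not decide whether the thirteen points of
$L_+$ carry characters, we give no value for $m$, and the question whether $\Lambda_0=\Lambda$ remains open.
\end{remark}

\noindent
The proof of Theorem \ref{main} goes as follows. A character of $\Lambda$ yields a Lie algebra in a tensor
category. We show that a minimal $sl_2$-triple can be adjoined without collapsing the category.
On the exceptional line, the centralizer of the triple is a Lie algebra whose parameters
violate (F3), apart from finitely many cases.

\bigskip
\noindent
{\large\bf Acknowledgments}

\medskip
\noindent
Several ingredients are borrowed. Lemma \ref{six} is a variant, for invertible $t$, of Kneissler's
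six-legged relation \cite{Kn1} and of the four-legged relation suggested by Vogel (see \cite{Kn2});
we prove it in the form we need. Adjoining points to a tensor category by means of a commutative
algebra is a technique of Deligne \cite{De2}. Formula (\ref{premet}) is Premet's identity for extremal
elements (see \cite{CSUW}), and Lemma \ref{char} is a characteristic identity in the sense of \cite{Ko}.
The space $W$ in section \ref{sectcent} is a symplectic triple system \cite{YA}. For simple complex
Lie algebras, the product in (\ref{trace}) and the parameters of the centralizer appear in the work
of Landsberg and Manivel \cite{LM}. Their dimension formula for Cartan powers suggested section \ref{sectcone}.

\section{The ladder relations}

Tensor categories are additive, idempotent complete, symmetric monoidal, and linear over a
commutative ring $\kk$. Morphisms are written as formulas in variables $a,b,x,z,\ldots\in\g$.
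A formula with a repeated variable stands for its multilinearization, and its {\sl span} is the
image of that morphism.

We identify $a\otimes b$ with the operator $x\mapsto(b,x)a$, so that $S^2=S^2\g$ consists of the
symmetric operators. Put $a\cdot b=a\otimes b+b\otimes a$ and $\{S,T\}=ST+TS$. We abbreviate
$\ad x$, $\ad z$, $\ad\xi_i$ by $X$, $Z$, $\Xi_i$, and later use $E,F,H,Y$ in the same way.
If $\Xi_i\Xi_i=2t$, then
$$\psi(x\otimes z)=XZ,\quad \psi(T)=\Xi_iT\,\Xi_i,\quad \psi(\id)=2t\,\id,\quad \psi(Z)=tZ,\quad
\tau(T)=\tr(T)\,\id .$$
The Casimir operator of $\g\otimes\g$ is $4t-2\psi$, so $\psi$ commutes with all equivariant endomorphisms.

\begin{definition}
Let $\chi:R_0\to\kk$ be a homomorphism, and denote images under $\chi$ by the same letters.
We say that $\g$ is {\sl of type} $\chi$ if $\Xi_i\Xi_i=2t$ and, for all $n\ge1$,
\begin{equation}\label{wheel}
(-1)^{n+1}\tr(\Xi_{i_1}\cdots\Xi_{i_n}Z)\;\Xi_{i_1}\cdots\Xi_{i_n}=\tfrac12(y_n+t^n)\,Z .
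\end{equation}
For $d\in\kk$, let $\cC(\chi,d)$ be the tensor category generated by all graphs, modulo (AS), (IHX),
these relations and $\dim\g=d$.
\end{definition}

\noindent
The left side of (\ref{wheel}) is the graph $x_n$. So inserting $\varphi(P)$ at a vertex multiplies
the bracket by $\chi(P)$. If $\kk$ is a field, $t\ne0$ and $\g\neq0$, then the bracket is nonzero, and hence $\chi(\ker\varphi)=0$.

Conversely, suppose that $\chi$ comes from a homomorphism $\Lambda\to\kk$. By (F2) we can assign
to a strand, a circle, $\lambda\cdot$bubble and $\lambda\cdot$theta the values $1$, $d$, $2t\chi(\lambda)$ and
$2td\chi(\lambda)$. Extended multiplicatively over components, this {\sl evaluation} respects the relations of
$\cC(\chi,d)$ on graphs with no legs or two legs. In particular $\g\ne0$ in $\cC(\chi,d)$ if $\kk\neq0$.

\medskip
Let $\g$ be of type $\chi$. We consider operators $V\in\kk[\psi]+\kk\tau$ on $S^2$; note that
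$\psi\tau=\tau\psi=2t\tau$. Define $\br V\in\kk$ linearly by $\br{\psi^n}=y_n$ and $\br\tau=2$. Then
\begin{equation}\label{closure}
V(a\cdot[z,\xi_i])\,\xi_i=-\br V\,[z,a].
\end{equation}
For $V=1$ and $V=\tau$ this is immediate. For $V=\psi^n$ it is equivalent to (\ref{wheel}), because
$\psi^n(b\otimes a)=\psi^n(a\otimes b)+t^{n-1}\ad[b,a]$. From (\ref{rec}) we get
\begin{equation}\label{values}
y_3=7t^3-3\omega,\qquad y_4=9t^4-4t\omega,\qquad y_5=23t^5-17t^2\omega+3\omega_1 .
\end{equation}

The invariant tensor $V(a,b;c,d)=(c,V(a\cdot b)d)$ is symmetric within each pair and under exchange
of the pairs. We say that $V$ is of {\sl curvature type} if the cyclic sum over $b,c,d$ vanishes,
and {\sl reduced} if in addition $\br V=0$. For example, $\psi$ and $\delta=1-\tau$ are of curvature
type, and $1+\frac12\tau$ is totally symmetric. Define
$$\hat V(a,b,c,d)=V(a,c;b,d)-V(a,d;b,c),\qquad V^\times(T)\,a=V(a\cdot\xi_i)\,T\xi_i .$$
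The tensor $\hat V$ has the symmetries of a Riemann tensor. We have $V^\times=2V$ if $V$ is totally
symmetric, and $V^\times=-V$ if $V$ is of curvature type. Equation (\ref{closure}) gives
\begin{equation}\label{ptr}
(\psi V)^\times(\id)=2t\,\br V\,\id .
\end{equation}
Write $\psi_{ij}$ for $\psi$ acting on the arguments $i,j$ of a tensor, and put $N=\psi(\psi-2t)$.

\begin{lemma}\label{four}
If $V$ is totally symmetric, then $(\psi-\frac23t)V$ is of curvature type. If $V$ is reduced, then
$\psi_{12}\hat V=0$, the operator $(\psi-\frac43t)V$ is totally symmetric, and $NV$ is of curvature type.
\end{lemma}

\pf{} On invariant $4$-tensors we have $\psi_{12}+\psi_{13}+\psi_{14}=2t$. This is the first claim.

Let $V$ be reduced. The operator $\psi$ maps antisymmetric tensors into $\ad\g$, and
$\hat V([z,\xi_i],\xi_i,c,d)=0$ by (\ref{closure}). So $\psi_{12}\hat V=0$.
Let $V_j$ be the version of $V$ in which argument $1$ is paired with argument $j$. Then
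$V_2+V_3+V_4=0$ and $\psi_{12}V_3=\psi_{12}V_4=-\frac12\psi_{12}V_2$, and likewise with the indices permuted. Hence
$$2t\,V_2=\tfrac32\psi_{12}V_2-\tfrac12(\psi_{12}V_2+\psi_{13}V_3+\psi_{14}V_4),$$
and the expression in parentheses is totally symmetric. The last claim follows from
$N=(\psi-\frac23t)(\psi-\frac43t)-\frac89t^2$. \qed

\noindent
By Lemma \ref{four} and (\ref{values}), the operators
$$G_0=\psi+t\delta,\qquad G_1=NG_0-\omega\delta,\qquad G_2=NG_1+\omega_1\delta$$
are reduced. Also $\psi^2-\frac13t\psi=(\psi-\frac43t)G_0+\frac43t^2(1+\frac12\tau)$ is totally symmetric.

Let $\check V$ act on antisymmetric operators by
$(b,\check V(c\otimes d-d\otimes c)\,a)=\frac13\hat V(a,b,c,d)$.

\begin{lemma}\label{five}
If $V$ is reduced and $S\in S^2$, then
$\check V\{Z,(\psi+t)S\}=t\,\{Z,VS\}-\ad\big((\psi VS)z\big)$.
\end{lemma}

\pf{} Let $\theta_S(a,b,z)=(b,\check V\{Z,S\}\,a)$ and $T=VS$. For $S=x\otimes x$ we have
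$3\theta_S(a,b,z)=\hat V(a,b,[z,x],x)$ and $\hat V(a,x,b,x)=3(a,Tb)$. With $v=[b,x]$, put
$$A_0=\hat V([a,b],x,b,x),\quad A_1=\hat V(a,v,b,x),\quad A_2=\hat V(a,x,b,v),\quad A_3=\hat V(a,b,v,x).$$
Invariance of $\hat V(a,x,b,x)$ under $b$ gives $A_1+A_2=A_0$. Invariance of $\hat V(a,b,b,x)$ under $x$
and of $\hat V(b,x,b,x)$ under $a$ gives $A_1+A_3=-A_0$. The Bianchi identity gives $A_2+A_3=A_1$.
So $A_1=0$ and $A_3=-A_0$, that is, $\theta_S(a,b,b)=-([a,b],Tb)$.

Put $\kappa_T(a,b,z)=([a,b],Tz)$. We have shown that $\eta_S=\theta_S+\kappa_T$ is totally antisymmetric.
The map $S\mapsto\eta_S$ commutes with the Casimir operator, so
$\eta_{(\psi+t)S}=(\psi_{12}+\psi_{13}+\psi_{23})\eta_S$. Lemma \ref{four} gives $\psi_{12}\eta_S=t\kappa_T$.
Thus $\eta_{(\psi+t)S}$ is $t$ times the cyclic sum of $\kappa_T$. Subtracting $\kappa_{(\psi+t)T}$ leaves
$$\theta_{(\psi+t)S}(a,b,z)=t\,([b,z],Ta)+t\,([z,a],Tb)-([a,b],(\psi T)z),$$
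which is the assertion. \qed

\begin{lemma}\label{six}
Let $t$ be invertible.
\begin{enumerate}
\item[a)] If $V$ is reduced and $S,T\in S^2$, then
$[\psi(\psi+t)T,\ \psi VS]=[\psi VT,\ \psi(\psi+t)S]$.
\item[b)] $N(\omega G_1+\omega_1G_0)=0$ on $S^2$.
\end{enumerate}
\end{lemma}

\pf{} a) Define $\varepsilon(T,S)\in\g$ by $(x,\varepsilon(T,S))=\frac12\tr(S[X,T])$. This pairing is
antisymmetric, and $\psi$ and $V$ can be moved from one argument to the other. Also
$\varepsilon(z\otimes z,S)=ZSz$. Replace $S$ by $[Z,S]$ in Lemma \ref{five} and use
$\{Z,[Z,S]\}=[\psi(z\otimes z),S]$. This gives
$$\check V[\psi T,(\psi+t)S]=t\,[\psi T,VS]-\ad\varepsilon(T,\psi VS).$$
Now replace $T$ by $(\psi+t)T$ and $S$ by $\psi S$. The left side and the last term become
antisymmetric in $S,T$. So the middle term is antisymmetric too, and this is a).

b) Consider the contraction that turns $[T,V'(a\cdot b)]$ into the operator
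$a\mapsto[T,V'(a\cdot\xi_i)]\,\xi_i$, which equals $TV'^\times(\id)-V'^\times(T)$.
For $V'=\psi\delta$ the result is $(\psi-2t)T$. If $V$ is reduced, then $(\psi V)^\times=2(\psi-2t)V$ by
Lemma \ref{four}, so for $V'=\psi V$ the result is $-2(\psi-2t)VT$.
Part a), with $V=G_1$ and with $NS$ in place of $S$, reads
$$[\psi(\psi+t)T,\ \psi(G_2-\omega_1\delta)S]=[\psi G_1T,\ \psi(G_1+\omega\delta)S].$$
Contraction gives $N(\psi+t)(2G_2+\omega_1)=N(2G_1-\omega)G_1$. Since $N\delta=N$, we also have
$N(\psi+t)G_2=N\big((G_1+\omega)G_1+\omega_1G_0\big)$. Together these give b). \qed

\noindent
If $\chi$ is the evaluation at a point $(\alpha,\beta,\gamma)$, we put
$$G=G_1+\sigma G_0=(\psi-\alpha)(\psi-\beta)(\psi-\gamma)+p\tau .$$
The recursion (\ref{rec}) then says that $\br{\psi^nG}=0$ for all $n\ge0$.

\begin{remark}\label{cubic}
A metric Lie algebra with $\Xi_i\Xi_i=2t$ and $G=0$ on $S^2$ is of type $\chi$. Indeed,
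(\ref{closure}) holds for $V=\tau,1,\psi,\psi^2$ by the value of the Casimir operator. The equations
$\psi^nG=0$ then give it for all powers of $\psi$.
\end{remark}

\section{The extremal cone}\label{sectcone}

In this section and the next, $\kk$ is a field and $\chi$ is the evaluation at a point
$(-2,\beta,\gamma)$. We assume
\begin{equation}\label{NR}
\beta\gamma\ne0,\qquad t\notin\{2,0,-1,-2,\ldots\},\qquad
\tfrac\beta2,\ \tfrac\gamma2,\ t-\tfrac\beta2,\ t-\tfrac\gamma2\notin\{-2,-3,\ldots\}.
\end{equation}
We work in $\cC=\cC(\chi,d)$ with $d=(t+1)(2t-\beta)(2t-\gamma)/\beta\gamma$, so that $G(\id)=0$.
We do not assume that $G=0$.

The space $\kk[\psi]G$ is spanned by the reduced operators $N^jG$ and the totally symmetric operators
$(\psi-\frac43t)N^jG$. By (\ref{ptr}) and $G^\times=-G$, every $V\in\kk[\psi]G$ satisfies $V^\times(\id)=0$. Put
$$b_0=2+\tfrac13t,\qquad \Delta=(b_0-\beta)(b_0-\gamma)=\beta\gamma-\tfrac23tb_0,\qquad
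r=(\psi+2)(\psi-b_0)-b_0\tau .$$
The operator $r=\psi^2-\frac13t\psi-2b_0(1+\frac12\tau)$ is totally symmetric, and
\begin{equation}\label{psir}
\psi r=G+\tfrac23t\,r-\Delta(\psi+2\delta).
\end{equation}

Embed $\cC$ in the category of linear functors from $\cC^{\rm op}$ to vector spaces, with the Day tensor
product. This category is abelian, its tensor product is right exact, and the objects of $\cC$ are
projective in it. Let $\cA=\bigoplus\cA_k$ be the symmetric algebra of $\g$ modulo the ideal generated by
$(\psi+2)S^2$. There is a tautological point $e$ of $\g$ with coefficients in $\cA$, such that
$\bar z=(z,e)$ is the generator of $\cA$ given by $z\in\g$. By construction
$$\psi(e\otimes e)=E^2=-2\,e\otimes e .$$
Taking traces gives $(e,e)=0$, as $t\ne-1$. Let $y=[z,e]$. Then $[y,e]=-2\bar ze$, and equivariance gives
$\psi(y\cdot e)=\{Y,E\}=-2\,y\cdot e$. Hence
\begin{equation}\label{premet}
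YE=-\bar zE-y\cdot e .
\end{equation}
Lemma \ref{six}\,a) with $V=G$ and $S=e\otimes e$ shows, as $t\ne2$, that
\begin{equation}\label{comm}
\bar z\,Te=(Te,z)\,e\qquad\mbox{for }T\in\psi(\psi+2)(\psi-\beta)(\psi-\gamma)S^2 .
\end{equation}

The Lie algebra $\g$ acts on $\cA$ by derivations. Let $\Omega$ be the action of $\xi_i\otimes\xi_i$ on
$\cA\otimes\g$. It kills $\cA_0\otimes\g$, and for $s\in\cA\otimes\g$ and $T\in\g\otimes\g$ we have
\begin{equation}\label{leib}
\Omega(\bar zs)=\bar z\,\Omega s+[[z,e],s],\qquad \Omega(Te)=-\psi(T)\,e .
\end{equation}
Fix $k\ge2$ and put $n=k-1$. Let $\pi:\cA_k\otimes\g\to\cA_{k+1}$ be the multiplication $s\mapsto(s,e)$.

\begin{lemma}\label{char}
The kernel of $\pi$ is annihilated by
$$\Pi(\Omega)=(\Omega+2t+2n)(\Omega+t)(\Omega+t+k)\,\Omega\,(\Omega+\beta)(\Omega+\gamma)(\Omega-n).$$
\end{lemma}

\pf{} Define $U_0\subset\dots\subset U_4$ by adding the spans of the following expressions one at a time:
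$$\bar z^ne,\qquad \bar z^n[z,e],\qquad \bar z^n[x,e],\qquad \bar z^n\,Te\ \ \big(T\in(\psi+2)S^2\big),\qquad
\bar z^n(\bar xx'-\bar x'x).$$
Since $\cA$ is a quadratic algebra, $\ker\pi\subset U_4$. With $y=[z,e]$ we have
$\Omega(\bar z^ns)=\bar z^n\Omega s+n\bar z^{n-1}[y,s]$. So $\Omega$ acts on $U_0$ by $-2t-2n$ and on $U_1/U_0$ by $-t$.

Let $s=[x,e]$. Then $\Omega s=-ts$, and (\ref{premet}) gives $[y,s]=-\bar zs+\bar xy+(y,x)e$.
Polarization gives $\bar z^ns+n\bar z^{n-1}\bar xy\in U_1$. So $\Omega$ acts on $U_2/U_1$ by $-t-k$.

Let $s=Te$ with $T\in(\psi+2)S^2$. Then $T$ is orthogonal to $[x,e]\cdot e$, so $[e,s]=0$ and
$[y,s]=[[z,s],e]$. Thus $\Omega(\bar z^nTe)\equiv-\bar z^n(\psi T)e$ modulo $U_2$. By (\ref{comm}) and $n\geq1$,
the operator $\Omega(\Omega+\beta)(\Omega+\gamma)$ kills $U_3/U_2$.

Let $s=\bar xx'-\bar x'x$. Then $\Omega s=[[x,x'],e]$. Moreover
$[y,x]=-\frac12\psi(x\cdot z)e-\frac12[[x,z],e]$, which modulo $U_3$ may be replaced by $\bar zx+\bar xz$.
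So $[y,s]$ may be replaced by $\bar zs$, and $\Omega$ acts on $U_4/U_3$ by $n$. \qed

\noindent
We now pass to $\cA\otimes\cA$, with its two tautological points $e$ and $f$. The operator $\Omega$ acts through the
first factor only. Put $u=(e,f)$ and $h=[f,e]$, so that
$$He=-2ue,\qquad Hf=2uf,\qquad (h,h)=2u^2 .$$
Let $q(V)$ be the operator $x\mapsto V(x\cdot f)\,e$. Its trace is $(V^\times(\id)f,e)$.

\begin{lemma}\label{kill}
If $V=r$ or $V\in\kk[\psi]G$, then $E\,q(V)=H\,q(V)=0$.
\end{lemma}

\pf{} The operator $V$ kills $e\otimes e$ and $f\otimes f$, hence also $[z,e]\cdot e$ and $[z,f]\cdot f$.
For $T=V(x\cdot f)$ this gives $ETe=0$ and $[F,T]=0$. Therefore $HTe=-EFTe=-ETh$, and it is enough to show that
$V(x,f;x',h)=0$.

We may assume that $V$ is totally symmetric or reduced. In the first case the claim follows from
$V(f\cdot h)=0$. In the second case the same equation gives $V(x,f;x',h)+V(x,h;x',f)=0$. The difference of
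these two terms is $\hat V(x,x',f,h)$. It vanishes by Lemma \ref{five} with $z=e$ and $S=f\otimes f$, because
$\{E,S\}=f\otimes h-h\otimes f$ and $t\ne2$. \qed

\begin{lemma}\label{cone}
If $\psi+2$ is not invertible on $S^2$, then $u$ is not nilpotent.
\end{lemma}

\pf{} The element $u^2$ is the image of the identity of $S^2$ in $\cA_2\otimes\cA_2$. If it vanishes, then
$1=(\psi+2)D+D'(\psi+2)$ for some $D,D'\in\End(S^2)$. Since $\psi$ is central, $\psi+2$ is then invertible.
So $u^2\ne0$, and it remains to show that $u^{k+1}=0$ implies $u^k=0$ for $k\ge2$.

We first construct an approximate eigenvector of $\Omega$. On an operator $M$ we let $\Omega$ act by
$(\Omega M)x=\Omega(Mx)$. We have
$$q(1)=u\,\id+f\otimes e,\qquad q(\psi)=-2H-EF,\qquad q(\tau)=2\,e\otimes f,$$
and (\ref{leib}) gives
\begin{gather*}
\Omega(uM)=u\,\Omega M+HM,\qquad \Omega q(V)=-q(\psi V),\qquad \Omega(f\otimes e)=H+EF,\\
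\Omega(EF)=-tEF,\qquad \Omega(h\otimes h)=-t\,h\otimes h-HEF,\qquad \Omega(e\otimes f)=-2t\,e\otimes f .
\end{gather*}
In particular $2\,\Omega H=q(\psi^2)+tEF$. From (\ref{premet}), and by letting $f$ act twice on
$(\psi+2)(e\otimes e)=0$, we get
$$HEF=h\otimes h-uEF-2u\,e\otimes f,\qquad H^2=-2\,h\otimes h+u\,(H+2EF+2\,e\cdot f).$$
By Lemma \ref{kill} the space $\cE=u^nq(\kk[\psi]G)$ is stable under $\Omega$. Its elements have trace zero. Put
$$(M_1,\ldots,M_7)=\big(u^k\id,\ \ u^nf\otimes e,\ \ u^nH,\ \ u^nq(r),\ \ u^nEF,\ \ u^{n-1}h\otimes h,\ \ u^ne\otimes f\big).$$
The formulas above, Lemma \ref{kill} and (\ref{psir}) give, modulo $\cE$,
\begin{align*}
\Omega M_1&=kM_3,\\
\Omega M_2&=2nM_2+M_3+M_5,\\
\Omega M_3&=b_0M_1+(b_0+2n)(M_2+M_7)+(n-\tfrac t3)M_3+\tfrac12M_4+(2n+\tfrac t3)M_5-2nM_6,\\
\Omega M_4&\equiv-\tfrac23tM_4+\Delta\,(2M_1+2M_2-2M_3-M_5-4M_7),\\
\Omega M_5&=-(t+n)M_5+nM_6-2nM_7,\\
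\Omega M_6&=M_5-(t+1)M_6+2M_7,\\
\Omega M_7&=-(2t+2n)M_7 .
\end{align*}
Put $c=2k+\frac23t$. Comparing coefficients shows that $\Omega\Phi\equiv2k\,\Phi$ modulo $\cE$, where
\begin{align*}
\Phi={}&\Big(b_0+\frac{\beta\gamma}{2k}\Big)M_1+\Big(kb_0+\frac{\beta\gamma}2+nc\Big)M_2+cM_3+\frac12M_4\\
&+\Big(2k-1+\frac t3\Big)M_5-nM_6+\Big(b_0-\frac{2n+\beta\gamma}{2k+t-1}\Big)M_7 .
\end{align*}
The traces of $M_1,\ldots,M_7$ are $u^k$ times
$$d,\qquad 1,\qquad 0,\qquad \tfrac{20}3t^2-2b_0(d+2),\qquad 2t,\qquad 2,\qquad 1;$$
the fourth value comes from $r^\times=2r$. Hence $\tr\Phi=\rho_ku^k$, with
\begin{align}
\rho_k&=\frac{(t+1)(2t^2-4t+\beta\gamma)}{2k}+\frac{\beta\gamma}2+2k^2+5kt+4t^2-3t-2k-\frac{2n+\beta\gamma}{2k+t-1}\nonumber\\
&=\frac{(t+k-1)(t+2k+1)(2t+2k-\beta)(2t+2k-\gamma)}{2k\,(t+2k-1)} .\label{trace}
\end{align}
By (\ref{NR}), both $\rho_k$ and $\Pi(2k)$ are nonzero.

Now suppose that $u^{k+1}=0$. By Lemma \ref{char}, $\Pi(\Omega)$ factors through $\pi$. We have $\pi(u^kf)=u^{k+1}=0$ and
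$\Omega(u^kf)=2k\,u^kf$, so $u^kf=0$. Exchanging the two factors $\cA$ gives $u^ke=0$. Each $(M_jx,e)$ is a
scalar multiple of $u^k\bar x$, so $\pi(\Phi x)=0$ and $\Pi(\Omega)\Phi=0$. Taking the trace gives
$\Pi(2k)\rho_ku^k=0$. \qed

\section{The centralizer relations}\label{sectcent}

We keep (\ref{NR}), assume that $\psi+2$ is not invertible on $S^2$, and require in addition
\begin{equation}\label{GP}
\beta\ne\gamma,\qquad \beta,\gamma\notin\{2,4\},\qquad t\notin\{\tfrac32,4\}.
\end{equation}
The element $u$ is homogeneous and not nilpotent, so the algebra $(\cA\otimes\cA)/(u-1)$ is nonzero. We extend
scalars to the tensor category of its modules. There $(e,-h,f)$ is an $sl_2$-triple. It spans a nondegenerate
subalgebra $\s$, and $E^2=F^2=0$ on $\s^\perp$. So $U(sl_2)$ acts on $\s^\perp$ through $\kk\times M_2(\kk)$, and
$$\g=\s\oplus\h\oplus W\oplus FW .$$
Here $\h$ is the centralizer of $\s$, and $W$ is the eigenspace $[E,F]=1$. From $\tr H^2=2t(h,h)=4t$ we get
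$\dim W=2t-4$, so $W\ne0$.

Define a symplectic form on $W$ by $[a,b]=\br{a,b}e$, that is, $\br{a,b}=(Fa,b)$. Define $\mu:S^2W\to\h$ by
$(\mu(a,b),z)=\br{za,b}$. Then $[a,Fb]=-\mu(a,b)-\frac12\br{a,b}[e,f]$, and the Jacobi identity for $a,b,Fc$ reads
$$\mu(b,c)a-\mu(a,c)b=\br{a,b}c+\tfrac12\br{a,c}b-\tfrac12\br{b,c}a .$$
Let $\zeta_j\otimes\zeta_j$ be the inverse of the form on $\h$. For $M\in\End(W)$ let $M^*$ be the symplectic
adjoint, and put $\pr(M)=\tr(\zeta_jM)\zeta_j\in\h$. With $M=\br{c,\cdot\,}\,b$, the last identity becomes
\begin{equation}\label{triple}
\zeta_jM\zeta_j=\pr(M)+M^*-\tfrac12M+\tfrac12\tr M .
\end{equation}
By linearity this holds for all $M$. Note that $z^*=-z$ for $z\in\h$, and that $\pr(M)=0$ if $M^*=M$.
Taking $M=1$ gives $\zeta_j\zeta_j=t-\frac32$ on $W$.

Define $I\in\End(\h)$ by $(Iz,z')=\tr_W(zz')$. This operator is self-adjoint and $\h$-equivariant. Comparing Killing
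forms shows that the Casimir operator of $\h$ on itself is $2(t-I)$.

\begin{lemma}\label{split}
The algebra $\h$ is an orthogonal sum of commuting ideals $\h_0\oplus\h_\beta\oplus\h_\gamma$, with $I=\lambda$ on $\h_\lambda$.
If $c_\lambda$ is the Casimir operator of $\h_\lambda$ on $W$, then $2\sum_\lambda(\lambda-b_0)c_\lambda=3\Delta$.
\end{lemma}

\pf{} For $T\in(\psi+2)S^2$ let $s(T)$ be the $\h$-component of $Te$. Let $a\in W$. Then $T$ is orthogonal to the tensor
obtained by letting $Fa$ act twice on $e\otimes e$. This means that $(Ta,a)=(Te,\mu(a,a))=(Fs(T)a,a)$. So the block
$W\to FW$ of $T$ is $F\circ s(T)$. For $z\in\h$ we obtain
$$(z,\psi(T)e)=\tr(TEZ)=\tr_W(s(T)z),$$
that is, $s(\psi T)=Is(T)$. Also $s\big((\psi+2)(z\cdot f)\big)=2z$. Now (\ref{comm}), with $f$ in place of $z$,
gives $I(I-\beta)(I-\gamma)=0$. This proves the first claim.

By total symmetry, $r(e\cdot f)=q(r)$. By Lemma \ref{kill} this symmetric operator takes values in $\h$. So it
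vanishes on $\h^\perp$, and by the formulas for $s$ it equals $2(I-b_0)$ on $\h$. Hence $\psi r(e\cdot f)$ acts on $W$ as
$2\sum(\lambda-b_0)c_\lambda$.

We compare this with (\ref{psir}). Since $G$ is of curvature type, $G(e\cdot f)x=-G(x\cdot f)e-G(x\cdot e)f$. By Lemma
\ref{kill} and its mirror image, $H$ kills this element. As $G(e\cdot f)$ commutes with $H$, it vanishes on $W$. Finally,
$(\psi+2\delta)(e\cdot f)=EF+FE+2\,e\cdot f-4$ acts on $W$ as $-3$. \qed

\begin{lemma}\label{one}
Exactly one of the ideals $\h_\lambda$, $\lambda\in\{0,\beta,\gamma\}$, acts nontrivially on $W$. For this $\lambda$,
\begin{equation}\label{key}
(\lambda-b_0)(2t-3)=3\Delta .
\end{equation}
\end{lemma}

\pf{} All products below are taken in $\End(W)$. If $y\in\h_\lambda$ and $M$ commutes with $\h_\lambda$, then
\begin{equation}\label{pull}
\zeta_j\,yM\zeta_j=y\,\zeta_jM\zeta_j-(t-\lambda)\,yM .
\end{equation}
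Take $M=z\in\h_{\lambda'}$ with $\lambda'\ne\lambda$. By (\ref{triple}), $\zeta_jyz\zeta_j=\frac12yz$ and
$\zeta_jz\zeta_j=(\lambda'-\frac32)z$. So $(\lambda+\lambda'-\beta-\gamma)\,yz=0$. It follows that $\h_0\h_\beta=\h_0\h_\gamma=0$.

Next let $y\in\h_\beta$, $z\in\h_\gamma$ and $M=z^2$. By (\ref{triple}),
$\zeta_jz^2\zeta_j=\frac12z^2+\frac12\gamma(z,z)$ and $\zeta_jyz^2\zeta_j=\pr(yz^2)-\frac32yz^2$. So (\ref{pull}) becomes
$$(4-\gamma)\,yz^2=\pr(yz^2)-\tfrac12\gamma(z,z)\,y .$$
Since $t-\beta=\gamma-2\ne0$, we have $\h_\beta=[\h_\beta,\h_\beta]$, so $\pr(yz^2)$ has no component in $\h_\gamma$.
Since $\gamma\ne4$, it follows that $yz^2$ commutes with $\h_\gamma$. Hence $y\,[\zeta,z^2]=0$ for all $\zeta\in\h$, and
$y\,\zeta_jz^2\zeta_j=(t-\frac32)\,yz^2$. This gives the Clifford relation
$$(t-2)\,y\,(zz'+z'z)=\gamma\,(z,z')\,y\qquad(z,z'\in\h_\gamma).$$
Let $z'\otimes z''$ be the inverse of the form on $\h_\gamma$, and multiply on the right by $z''$.
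We obtain the first of the following equations, and the second follows by symmetry:
$$2\,yz\,c_\gamma=\Big(t-\gamma+\frac\gamma{t-2}\Big)yz,\qquad
2\,yz\,c_\beta=\Big(t-\beta+\frac\beta{t-2}\Big)yz .$$
We know that $yz\,c_0=0$ and $c_0+c_\beta+c_\gamma=t-\frac32$. So the sum of the two equations gives
$t(t-4)\,yz=0$, and $\h_\beta\h_\gamma=0$.

The operators $c_\lambda/(t-\frac32)$ are therefore orthogonal idempotents with sum $1$. By Lemma \ref{split}, equation
(\ref{key}) holds whenever $c_\lambda\ne0$. It determines $\lambda$, so exactly one $c_\lambda$ is nonzero. This $c_\lambda$ is
invertible, so the other two ideals act by zero. \qed

\begin{lemma}\label{desc}
If $\gamma=2\beta-4$, then $\h_\beta$ is a nonzero metric Lie algebra whose type is the evaluation at $(-2,\beta-4,\beta)$.
\end{lemma}

\pf{} Here $t=3\beta-6$, $b_0=\beta$ and $\Delta=0$, so $\lambda=\beta$ in Lemma \ref{one}. Thus $\h_\beta\ne0$. The ideal
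$\h_\gamma$ acts trivially on $W$, so $I$ vanishes on it and $\h_\gamma=0$. The ideal $\h_0$ is an orthogonal direct factor of
$\g$, and we discard it. Then $\h=\h_\beta$ and $r(e\cdot f)=0$.

We claim that $r=0$. We know that $r(e\cdot x)=0$ for $x=f$ and for $x\in[\g,e]$. Letting $W$ act on $r(e\cdot f)=0$
gives the same for $x\in FW$. So the symmetric form $r(e,\cdot\,;\cdot,\cdot)$ is determined by its restriction to $\h$.
This restriction vanishes by invariance under $h$. By invariance again, $r$ vanishes as soon as one argument lies in the ideal
generated by $e$. This ideal contains $\s$, $W$, $FW$ and $\mu(W,W)$. The last of these is $\h$, because $\pr(z)=\beta z$. The claim follows.

Let $\psi'$ be the operator $\psi$ of $\h$. Define $T\mapsto\tilde T$ from $S^2\h$ to $\End(W)$ by $z\otimes z\mapsto z^2$, so that
$\tr\tilde T=\beta\tr T$. An operator $M=M^*$ on $W$ extends to an element of $S^2\g$ that commutes with $\s$ and vanishes on
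$\s\oplus\h$. In this notation $\psi T=\psi'T+\tilde T$. By (\ref{triple}), $\psi M$ acts on $W$ as
$\frac32M+\zeta_jM\zeta_j=2M+\frac12\tr M$. On $\h$ it acts as $2M^\dagger$, where $(M^\dagger z,z')=\tr_W(Mzz')$.
So the blocks of $r(T)=0$ on $\h$ and on $W$ are
$$(\psi'+2)(\psi'-\beta)T+2\,\tilde T^\dagger=\beta\tr T,\qquad
\big((\psi'-\beta+4)T\big)^\sim=\tfrac12\beta\tr T .$$
The Casimir operator of $\h$ is $2(2\beta-6)$, so $(\psi'-\beta+4)T$ has trace $(3\beta-8)\tr T$. Insert this element into the
first equation, and use the second together with $1^\dagger=\beta$. The result is
$$(\psi'+2)(\psi'-\beta)(\psi'-\beta+4)\,T=2\beta(\beta-4)\tr T .$$
This is the equation $G=0$ for the point $(-2,\beta-4,\beta)$, and Remark \ref{cubic} applies. \qed

\section{Implications}

\pf{ of Theorem \ref{main}} The nilradical is the intersection of all prime ideals. So it suffices to show that every homomorphism from $\Lambda$
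to an algebraically closed field kills $\varphi(\Pcl L_-L_+)$. Suppose that one does not, and let $\chi$ be its composite with
$\varphi$. Since $(\omega P)^2=\omega\cdot\omega P^2$ for $P\in R$, we have $\chi(\omega)\ne0$. Hence $\chi$ extends to $R$, and it is the evaluation
at a point $(\alpha,\beta,\gamma)$. By (F3) we may assume that $\gamma=2\alpha+2\beta$. From $L_+\ne0$ we get $\alpha\beta\ne0$.

Put $\nu=\beta/\alpha$, and use the grading to rescale so that $\alpha=-2$. Then
$$t=-6\nu-6,\quad \tfrac\beta2=-\nu,\quad \tfrac\gamma2=-2\nu-2,\quad t-\tfrac\beta2=-5\nu-6,\quad t-\tfrac\gamma2=-4\nu-4 .$$
Suppose that $t$ is a negative integer, or that one of the other four numbers is an integer $\le-2$. Then $\nu$ is rational with
denominator at most $6$, and $\nu>-1$. If this happens for both $\nu$ and $1/\nu$, then $\nu>0$ and $L_+=0$. So, after exchanging
$\alpha$ and $\beta$ before the rescaling if necessary, it does not happen.

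Now $\gamma=2\beta-4$ and $t=3\beta-6$. From $\Pcl L_-L_+\ne0$ we get
\begin{equation}\label{list}
\beta\notin\{1,\ \tfrac43,\ \tfrac32,\ \tfrac85,\ 2,\ \tfrac52,\ \tfrac83,\ 3,\ 4\}\cup\{\tfrac{10}3,\ 5,\ 6,\ 8,\ 12\}\cup\{0\}.
\end{equation}
Hence (\ref{NR}) and (\ref{GP}) hold. Since $\chi$ comes from $\Lambda$, we have $\g\ne0$ in $\cC(\chi,d)$.

Put $V=N(\psi-\beta)(\psi-\gamma)$. Lemma \ref{six}\,b) gives $(\psi+2)V=0$. By (\ref{values}),
$$\br V=-5t^2(t+\beta)(t+\gamma)+\omega\,(2t+3\beta+3\gamma)=-4(t+3)(t+\beta)(t+\gamma)\ne0 .$$
So $V\ne0$ by (\ref{closure}), and $\psi+2$ is not invertible.

Lemma \ref{desc} now shows that $\ker\varphi$ vanishes at $(-2,\beta-4,\beta)$. At this point
\begin{gather*}
t=2\beta-6,\qquad \omega=(2\beta-8)(3\beta-10)(3\beta-6),\qquad \Psl=(\beta-6)(\beta-2)(2\beta-4),\\
\Posp=(2\beta-10)(2\beta-2)(\beta-8)(\beta-4)(3\beta-4)(3\beta-8),\qquad \Pexc=\beta\,(4\beta-6)(12-\beta).
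\end{gather*}
By (\ref{list}) none of these is zero. This contradicts (F3). \qed

\pf{ of Corollary \ref{corchar}} If $\chi\varphi(\omega)=0$, then $\chi\varphi$ kills $\omega R$, so it is the evaluation at a zero of $\omega$.
Otherwise it extends to $R$, and by (F3) and Theorem \ref{main} it kills both $\Pcl\Pexc$ and $\Pcl L_-L_+$. \qed

\pf{ of Corollary \ref{cordel}} Put $\gamma=2\alpha+2\beta$. Multiplying the second equation in (\ref{exc}) by $\psi-\gamma$ gives $G=0$.
By Remark \ref{cubic}, $\ker\varphi$ vanishes at $(\alpha,\beta,\gamma)$, and hence so does $\Pcl L_-L_+$. The zeros of $\Pcl$ on the
exceptional line with $t\ne0$ are the ratios $2:-1$, $3:-2$, $4:-3$ and $5:-4$. \qed

\pf{ of Theorem \ref{growth}} Only the upper bound is needed. We treat $\omega\Lambda_0$ and $\Lambda_0/\omega\Lambda_0$ separately.

We have $\omega\Lambda_0=\Q[t]\omega+\varphi(\omega^2R)$. Put $P'=\Pcl^{m-1}(L_-L_+)^m$, with $m$ as in Theorem \ref{main}.
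By (F3) and Theorem \ref{main}, $\varphi$ kills $\omega^2\,t\Psl\Posp\,(\Pexc R+P'R)$. The polynomials $\Pexc$ and $P'$ are coprime,
so $R/(\Pexc,P')$ has bounded Hilbert function. The polynomial $t\Psl\Posp$ has degree $10$, so $R/(t\Psl\Posp)$ has Hilbert
function $\frac{10}6d+O(1)$. Hence $\omega\Lambda_0$ has dimension at most $\frac53d+O(1)$ in degree $d$.

It remains to show that $\Lambda_0/\omega\Lambda_0$ has bounded Hilbert function. For this we find a polynomial equation for $\psi$.

Let $\chi_0:R_0\to\Q[t^{\pm1}]$ be the map that fixes $t$ and kills $\omega R$. Over the field $\Q(t)$, it is the evaluation at
$(-2,-t,2t+2)$. This point satisfies (\ref{NR}) and (\ref{GP}), and it gives $\dim\g=3$. Here $3\Delta=-\frac{10}3t(2t+3)$ is not divisible by
$2t-3$, so (\ref{key}) is impossible. By Lemma \ref{one}, $\psi+2$ must be invertible on $S^2$ over $\Q(t)$.

Over $\Q[t^{\pm1}]$, the algebra $\End(S^2)$ of $\cC(\chi_0,3)$ is graded, where a graph counts half its trivalent vertices.
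So it equals $\mathcal{D}\otimes\Q[t^{\pm1}]$, where $\mathcal{D}$ is the part of degree zero, and $\psi_0=\psi/t$ is central in $\mathcal{D}$.
With $s=-2/t$, invertibility means that $\psi_0-s$ divides a nonzero element of $\Q[s]$ in $\mathcal{D}[s]$. Substituting
$s=\psi_0$ gives a nonzero homogeneous polynomial $D_1(t,\psi)$ that vanishes on $S^2$ in $\cC(\chi_0,3)$.

Now work in $\cC(\varphi,3)$ over $\kk=\Lambda_0[1/t]$. There $D_1\in\varphi(\omega R)\End(S^2)$, and therefore $D_1^7\in\omega^6\End(S^2)$.
Write
$$P=\Psl\Posp\Pexc=\sum_{j=0}^6P_j(t,\omega)\,\sigma^j .$$
By (F3), $\sum P_j\,\omega^{6-j}\omega_1^j=0$ in $\kk$. Lemma \ref{six}\,b) says that
$\omega_1(\psi+t)N=\omega\big(\omega-N(\psi+t)\big)N$. Hence $\omega^6D_2=0$ on $S^2$, where
$$D_2=N\sum_{j=0}^6P_j(t,\omega)\,\big(\omega-N(\psi+t)\big)^j(\psi+t)^{6-j}.$$
Setting $\omega=0$ turns $D_2$ into $N(\psi+t)^6P|_{\sigma=-N,\,\omega=0}$. This is a nonzero polynomial in $t$ and $\psi$, because
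$\omega$ does not divide $P$.

Thus $D_1^7D_2=0$ on $S^2$. After multiplication by a power of $t$, this holds in $\cC(\varphi,3)$ over $\Lambda_0$ itself.
We have found a homogeneous equation $\sum_ja_j(t,\omega)\,\psi^j=0$ in which not all $a_j(t,0)$ vanish.

Multiply this equation by $\psi^n$, apply (\ref{closure}), close the bracket up to a theta graph, and evaluate. This gives
$6t\sum_ja_j\,\varphi(y_{n+j})=0$ in $\Lambda$ for every $n\ge0$. So there are integers $i$ and $l$, independent of $n$, such that
$t^iy_{n+l}$ is a $\Q[t]$-linear combination of $y_n,\ldots,y_{n+l-1}$ in $\Lambda_0/\omega\Lambda_0$.

Each $y_n$ lies in $\Q t^n+\omega R$, and products of two elements of $\omega R$ vanish in $\Lambda_0/\omega\Lambda_0$. So in degree $d$ this
quotient is spanned by the elements $t^{d-n}y_n$ with $0\le n\le d$. Those with $l\le n\le d-i$ are redundant, which leaves at most $i+l$. \qed

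\end{document}
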